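\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{Def}[tm]{Definition}
\numberwithin{equation}{section}

\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\om}{\omega}
\newcommand*{\de}{\delta}
\newcommand*{\la}{\lambda}
\newcommand*{\vr}{\varrho}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\vp}{\varphi}
\newcommand*{\al}{\alpha}
\newcommand*{\ga}{\gamma}
\newcommand*{\ka}{\kappa}
\newcommand*{\Ev}{{\bf E}}
\newcommand*{\Pv}{{\bf P}}
\newcommand*{\Vv}{{\text{\bf Var}}}
\newcommand*{\Fc}{\mathcal F}
\newcommand*{\Wc}{\mathcal W}
\newcommand*{\sL}{\sqrt L}
\newcommand*{\hop}{\bigskip\noindent}
\newcommand*{\hip}{\smallskip\noindent}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Order $t^{3/4}$ current variance in attractive deposition processes with non-concave flux}
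\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the current of an attractive one-dimensional particle system with one conserved quantity, started from a deterministic step, can have variance of order $t^{3/4}$. This exceeds the order $t^{2/3}$ of the KPZ class. The result holds for all attractive misanthrope-type deposition processes with bounded occupation numbers and product stationary distributions, whenever the chord of the shock touches the hydrodynamic flux, in a nondegenerate way, at an intermediate density. The shock then splits into two shocks at a distance of order $t^{1/2}$, and the mean current deviates from its hydrodynamic value by order $t^{1/2}$. The three-state particle-antiparticle exclusion process is an example. The proof uses couplings and time reversal, and no exact solvability.
\end{abstract}

\noindent{\bf Keywords:} Deposition process, misanthrope process, current fluctuations, non-concave flux, shock splitting, KPZ universality

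\hop
{\bf 2020 Mathematics Subject Classification:} 60K35, 82C22

\section{Introduction}

A deposition process describes particles that jump between neighboring sites of $\Zb$, at rates that depend on the occupation of the two sites. The integrated particle current is the height of a growing wall of bricks. On the Euler scale the density solves $\vr_t+f(\vr)_x=0$, where $f$ is the hydrodynamic flux \cite{rez,bgrs}. This paper asks how large the current fluctuations created by the dynamics can be. We start the process from a deterministic configuration, so that there are no other fluctuations.

Two answers are familiar. For linear flux the fluctuations have order $t^{1/4}$, as for independent walks \cite{sep}. For curved flux the expected order is $t^{1/3}$, that of the Kardar--Parisi--Zhang (KPZ) class. For exclusion this scale governs rarefaction fans \cite{joh}, shocks \cite{fn}, and general initial data on the KPZ scale \cite{mqr,ach}. In equilibrium, variance of order $t^{2/3}$ across a characteristic was proved by Bal\'azs and Sepp\"al\"ainen \cite{bs} for asymmetric exclusion and by Bal\'azs and Komj\'athy \cite{bk} for the rate one zero range process. The aim stated in \cite{bk} is universality among systems with one conserved quantity and concave flux. Further progress in this direction, under microscopic concavity or convexity assumptions, is in \cite{bks,lns,gen}.

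The flux of an attractive process need not be concave or convex. Bal\'azs, Nagy, T\'oth and T\'oth \cite{bntt} showed that three states per site already allow two inflection points, and they solved the Riemann problem for that model. One might expect that the fluctuations are still at most of order $t^{1/3}$, since the system is locally in equilibrium and $t^{1/3}$ is the larger of the two orders above.

We show that this is false. Suppose that the entropy solution of a step is a single shock whose chord touches the graph of $f$ at an intermediate density $\vr_*$. Then the current through the shock has variance of order $t^{3/4}$. The upper and lower bounds match up to constant factors, and the exponent is the same for every process of the class. We know of no earlier example of a homogeneous attractive system with bounded occupations and nearest neighbor jumps in which deterministic initial data give current fluctuations larger than $t^{1/3}$.

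The mechanism is as follows. A layer of density $\vr_*$ forms inside the shock and behaves as a KPZ system in a box of some length $L$. In such a box the mean current differs from its infinite volume value by order $1/L$ per unit time, and the variance of the current grows at a rate of order $L^{-1/2}$. By conservation of particles, the accumulated excess current is proportional to $L$ itself. Heuristically, then,
\[
\mathrm dL=c\,L^{-1}\,\mathrm dt+c'L^{-1/4}\,\mathrm dB_t ,
\]
so $L$ has order $t^{1/2}$ and variance of order $t^{3/4}$.

The finite size correction $1/L$ goes back to Krug and Meakin \cite{km}. The rate $L^{-1/2}$ was computed for totally asymmetric exclusion in \cite{demu,dema} and proved for the KPZ equation in \cite{dgk,cdz}. Macroscopic splitting of shocks is discussed in \cite{ps,bntt}. The proofs of the rate $L^{-1/2}$ just cited use explicit descriptions of a system in a fixed box. Our box is created by the process itself, and no such description of its boundary layers is available, so we derive both finite size laws by comparison arguments.

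The proof borrows several ideas. The stationary estimate of Section \ref{sc:comp} uses the block doubling of the second order Boltzmann--Gibbs principle of Gon\c calves and Jara \cite{gj}, with monotonicity in place of the Dirichlet form. The barrier argument is a quantitative form of the method used for monotone schemes \cite{baso}. Lemma \ref{lm:sturm} is a version of Liggett's observation \cite{lig} that coupled nearest neighbor processes create no new sign changes.

\section{The deposition process and the results}\label{sc:res}

\noindent{\bf Construction of the process}

\hip
Fix an integer $K\ge1$ and let $I=\{0,\dots,K\}$. A height configuration is a sequence of integers $(h_i)_{i\in\Zb}$ with $\om_i=h_{i-1}-h_i\in I$. We regard $\om_i$ as the number of particles at site $i$. The height $h_i$ increases by one at rate $p(\om_i,\om_{i+1})$, which moves a particle from $i$ to $i+1$. It decreases by one at rate $q(\om_i,\om_{i+1})$. We make two assumptions.
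\begin{itemize}
\item[(A1)] The nonnegative rates $p(y,z)$ and $q(z,y)$ are nondecreasing in $y$, nonincreasing in $z$, and zero if $y=0$ or $z=K$.
\item[(A2)] There is a strictly positive probability measure $\mu$ on $I$ such that for $y\ge1$ and $z\le K-1$
\begin{align*}
\mu(y)\mu(z)\,p(y,z)&=\mu(y-1)\mu(z+1)\,p(z+1,y-1),\\
\mu(y)\mu(z)\,q(z,y)&=\mu(y-1)\mu(z+1)\,q(y-1,z+1).
\end{align*}
Also, $(p+q)(y,z)-(p+q)(z,y)=g(y)-g(z)$ on $I^2$ for some function $g$.
\end{itemize}
These assumptions cover all members with finite $I$ of the family of attractive processes with product stationary distributions in \cite{coco,exact,bks}.

Give each column two independent Poisson clocks, one for deposition and one for removal, with rate $\max(p+q)$. Each ring carries an independent mark that is uniform on $[0,\max(p+q)]$, and the move is made if the mark is below its current rate. Processes that use the same marked clocks are in the {\sl basic coupling}. By (A1) every update is a monotone map of the heights, and it commutes with adding a constant. Hence for every integer $n$
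\begin{equation}\label{eq:mono}
h(0)\le h'(0)+n\quad\Longrightarrow\quad h(t)\le h'(t)+n\quad\text{for all }t>0.
\end{equation}
We also use {\sl finite speed of propagation}. If the initial inequality holds only on a given interval, then it holds up to time $t$ on that interval shortened by $Ct$ at both ends, outside an event of the clocks of probability at most $Ce^{-t}$.

For $0<\vr<K$ let $\mu_\vr$ be the exponential tilt of $\mu$ with mean $\vr$. By (A2), the product measure with marginals $\mu_\vr$ is stationary, and the adjoint generator is that of the mirror image of the process \cite{coco,exact}. In terms of heights, in the stationary process
\begin{equation}\label{eq:rev}
h_i(t)\ \text{ and }\ -h_{-i}(-t)\ \text{ have the same law of space-time increments.}
\end{equation}
The flux is the real analytic function $f(\vr)=\Ev^\vr[(p-q)(\om_0,\om_1)]$. In the stationary process, $h_i(t)-h_0(0)$ has mean $f(\vr)t-\vr i$.

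\hop
{\bf Current fluctuations at a tangent step}

\begin{Def}
A pair of densities $\vr_\ell,\vr_r\in(0,K)$ is a {\sl tangent step} if there is a $\vr_*$ strictly between them such that the function
\[
\sgn(\vr_\ell-\vr_r)\bigl[f(\vr_*)+f'(\vr_*)(\vr-\vr_*)-f(\vr)\bigr]
\]
has simple zeros at $\vr_\ell$ and $\vr_r$, has a zero of order exactly two at $\vr_*$, and is positive at all other points between $\vr_\ell$ and $\vr_r$.
\end{Def}

With density $\vr_\ell$ on the left and $\vr_r$ on the right, the entropy solution is a single shock of speed $V=f'(\vr_*)$. We start the process from any deterministic configuration such that, for some constant $C_0$,
\begin{equation}\label{eq:init}
|h_i(0)+\vr_\ell i|\le C_0|i|^{1/3}\quad(i\le0),\qquad
|h_i(0)+\vr_r i|\le C_0|i|^{1/3}\quad(i\ge0).
\end{equation}
The net current seen by an observer who travels with the shock is $J(t)=h_{\lfloor Vt\rfloor}(t)$. Its hydrodynamic value is $j_*t$, where $j_*=f(\vr_*)-V\vr_*$. Our main result is the following.

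\begin{tm}\label{tm:main}
Assume {\rm(A1)} and {\rm(A2)}, let $(\vr_\ell,\vr_r)$ be a tangent step, and assume \eqref{eq:init}. For every real $m\ge1$ there are constants $0<t_0,C<\infty$ such that for all $t\ge t_0$
\begin{gather}
C^{-1}t^{1/2}\le\sgn(\vr_\ell-\vr_r)\bigl(\Ev J(t)-j_*t\bigr)\le Ct^{1/2},\label{eq:mean}\\
C^{-1}\le\Ev\biggl\{\Bigl|\frac{J(t)-\Ev J(t)}{t^{3/8}}\Bigr|^m\biggr\}\le C.\label{eq:mom}
\end{gather}
\end{tm}

\begin{cor}
Under the same assumptions, for $t\ge t_0$
\[
C^{-1}t^{3/4}\le\Vv\,J(t)\le Ct^{3/4}.
\]
\end{cor}

By contrast, Proposition \ref{pr:stat} below shows that the same process in equilibrium has current variance at most $Ct^{2/3}$ across the characteristic, at every density.

The variable $J(t)$ determines the whole profile, with an error smaller than its own fluctuations.

\begin{tm}\label{tm:shape}
Under the same assumptions let $\vr_\ell>\vr_r$. For every $n$, with probability at least $1-C_nt^{-n}$, all $i$ with $|i-Vt|\le t$ satisfy
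\[
\Bigl|h_i(t)-\max\bigl\{f(\vr_\ell)t-\vr_\ell i,\ J(t)-\vr_*(i-Vt),\ f(\vr_r)t-\vr_ri\bigr\}\Bigr|\le t^{0.37}.
\]
If $\vr_\ell<\vr_r$, the same holds with a minimum.
\end{tm}

Thus there are two shocks, one on each side of $Vt$, and the density between them is $\vr_*$. Up to an error $o(t^{3/8})$, their distances from $Vt$ are fixed multiples of $|J(t)-j_*t|$. They are therefore at a distance of order $t^{1/2}$ from each other, and they fluctuate in opposite directions on the scale $t^{3/8}$. We do not identify the limit law of these fluctuations.

\hop
{\bf An example}

\hip
Let $K=2$, $q=0$ and
\[
p(1,0)=p(2,1)=\tfrac12,\qquad p(2,0)=1,\qquad p(1,1)=c,\qquad 0<c<\tfrac1{16}.
\]
This is the particle-antiparticle process of \cite{bntt}. Assumption (A1) is clear, and (A2) holds with $\mu$ proportional to $(\sqrt c,1,\sqrt c)$ and $g(y)=y/2$. With $w=\mu_\vr(1)$ one finds $(\vr-1)^2=(1-w)^2-4cw^2$ and
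\[
f(\vr)-f(1)=\frac{1-4c}2\Bigl(\frac1{1+2\sqrt c}-w\Bigr)\Bigl(w-\frac{2\sqrt c}{1-4c}\Bigr).
\]
Hence
\[
\vr_\ell=1-\sqrt{\frac{1-4\sqrt c}{1-4c}},\qquad\vr_r=1+\sqrt{\frac{1-4\sqrt c}{1-4c}}
\]
is a tangent step with $\vr_*=1$ and $V=0$. The number of jumps across the bond at the origin has variance of order $t^{3/4}$.

The zeros in the definition are nondegenerate, so tangent steps persist when $\vr_*$ or the rates are changed slightly within our class. For a given process they form curves in the $(\vr_\ell,\vr_r)$ plane. In the phase diagram of \cite{bntt} such a curve separates the shock region from the shock--rarefaction--shock region.

\hip
Section \ref{sc:comp} develops the comparison tools. Sections \ref{sc:ub} and \ref{sc:lb} prove the upper and lower bounds on a single length scale, for a process confined between two walls. Section \ref{sc:end} removes the walls and combines the scales.

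\section{Comparison with stationary processes}\label{sc:comp}

The map $\om\mapsto K-\om$ preserves our class of processes, so we assume $\vr_\ell>\vr_r$. Constants $c,C>0$ may change from line to line. They depend on the rates, on the step, and on the parameters indicated. Throughout, $L$ is a large real number and
\[
\tau=L^{3/2}.
\]
An event holds {\sl with overwhelming probability} (w.o.p.) if for every $n$ its complement has probability at most $C_nL^{-n}$. The $L^m$ norm of a random variable is $\|\cdot\|_m$.

\hop
{\bf Couplings in the moving frame}

\hip
Interpolate the heights linearly in space and set
\[
H(x,t)=h_{x+Vt}(t)-f(\vr_*)t+\vr_*(x+Vt).
\]
We call $H$ a {\sl free solution}. Its {\sl sites} at time $t$ are the points $x$ with $x+Vt\in\Zb$. Note that $H(0,t)=J(t)-j_*t+O(1)$. Put
\[
G(u)=f(\vr_*-u)-f(\vr_*)+Vu,\qquad u_-=\vr_*-\vr_\ell<0<u_+=\vr_*-\vr_r.
\]
The {\sl stationary solution of slope $u$} is the one of density $\vr_*-u$. Its increments have the same mean as those of $P_u(x,t)=ux+G(u)t$, and its characteristic speed is $-G'(u)$. We have $G(u_\pm)=G(0)=0$, and on $[u_-,u_+]$
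\begin{equation}\label{eq:G}
-G(u)\ge cu^2\min(u-u_-,u_+-u),\qquad|G'(u)|\le C|u|.
\end{equation}
All solutions use the same clocks. Initial data of auxiliary stationary solutions are independent of everything else.

For $s\ge0$ define
\[
\vp_s(x)=\max\{u_-x,\ s,\ u_+x\}=\max_{u_-\le u\le u_+}\{ux+s\theta(u)\},
\]
where $\theta(u)=\min(1-u/u_-,\,1-u/u_+)$. In the original coordinates $\vp_s$ has slopes in $[-K,0]$. Rounding it up at the sites therefore gives a height configuration, which we denote by $\lceil\vp_s\rceil$. It lies between $\vp_s$ and $\vp_s+C$. ``Started from $\vp_s$'' means started from this configuration.

A {\sl confined solution} is kept between the {\sl floor} $\lceil\vp_0\rceil$ and the {\sl ceiling} $\lceil\vp_{6L}\rceil$. After every clock ring, and whenever one of these two walls changes, we take the maximum with the floor and the minimum with the ceiling. The walls coincide near the ends of, and outside, the window
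\[
\Wc=[-W,W],\qquad W=7L/\min(|u_-|,u_+).
\]
For confined solutions \eqref{eq:mono} holds with $n\ge0$. In the same way, moving the walls by $O(1)$ moves the solution by $O(1)$ for all time. So a change of the starting time changes the law of a solution only by a uniformly bounded error. The estimates below are stated for starting time $0$ and hold uniformly in the starting time.

Let $Q$ be a space-time parallelogram with horizontal bottom. Let $\partial Q$ consist of the bottom and the points of $Q$ within horizontal distance $2$ of its lateral sides. The {\sl comparison principle} says that $H\le H'$ on $\partial Q$ implies $H\le H'$ on $Q$ in each of the following cases:
\begin{itemize}
\item both solutions are free;
\item $H$ is confined, and $H'$ is free and above the floor in $Q$;
\item $H'$ is confined, and $H$ is free and below the ceiling in $Q$.
\end{itemize}
This follows by induction over the finitely many updates in $Q$.

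\hop
{\bf Stationary fluctuations}

\hip
Estimates on the scale $t^{1/3}$ are proved in \cite{bs,bk,bks,lns} under additional assumptions. We need the following one for every process of our class.

\begin{pr}\label{pr:stat}
Let $\vr$ lie in a compact subset of $(0,K)$. In the stationary process with $h_0(0)=0$, for $|\ka|\le1/2$, $t\ge0$ and $|i-f'(\vr)t|\le1$,
\[
\Ev\exp\{\ka(h_i(t)-\Ev h_i(t))\}\le C\exp\{C|\ka|^3t\}.
\]
\end{pr}
\begin{proof}
Let $0<|\ka|\le1$, $M=\ka^{-2}$, $v=f'(\vr)$ and $\bar h_y(s)=h_y(s)-f(\vr)s+\vr y$. Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Set
\[
\al_y=\chi\Bigl(\frac{y+1-vs}M\Bigr)-\chi\Bigl(\frac{y-vs}M\Bigr),\quad
\ell_s=\sum_y\al_y\bar h_y(s),\quad Z(s)=\Ev e^{\ka(\bar h_i(t)-\ell_s)}.
\]
The weights $\al_y$ lie in $[0,C/M]$, sum to one, and vanish outside an interval $\Lambda$ of $O(M)$ sites. Hoeffding's inequality gives $Z(t)\le C$ and $\Ev e^{\ka\ell_0}\le C$. We show that $|Z'(s)|\le C|\ka|^3Z(s)$ on $[0,t]$. The Cauchy--Schwarz inequality then gives the claim for $\ka/2$.

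{\sl Step 1: the derivative.} Let $N_s(h)=\Ev[e^{\ka\bar h_i(t)}\,|\,h(s)=h]$. Then $F=N_se^{-\ka\ell_s}$ is a function of $\om=\om(s)$ alone, and $Z=\Ev F$. Its dependence on distant sites is summable by finite speed of propagation. If $\mathcal L$ is the generator, then $\partial_sN_s=-\mathcal LN_s$ and $\Ev\mathcal LF=0$. With (A2) we get
\[
\Ev[e^{-\ka\ell_s}\mathcal LN_s]=\sum_y\Ev\bigl[F\{(e^{\ka\al_y}-1)p(\om_{y+1},\om_y)+(e^{-\ka\al_y}-1)q(\om_{y+1},\om_y)\}\bigr].
\]
Summation by parts gives $\partial_s\ell_s=-\sum_y\al_y\{f(\vr)+v(\om_y-\vr)\}+O(1/M)$ at fixed $h$. Therefore
\[
Z'=-\ka\sum_y\al_y\Ev[Fw_y]+O(|\ka|^3)Z,
\]
where $w_y=(p-q)(\om_{y+1},\om_y)-f(\vr)-v(\om_y-\vr)$. It remains to prove
\begin{equation}\label{eq:BG}
\sum_{y\in\Lambda}|\Ev[Fw_y]|\le CZ.
\end{equation}

{\sl Step 2: monotonicity.} Changing one $\om_y$ by one shifts the heights on a half-line by one. By \eqref{eq:mono} this changes $\log F$ by at most $|\ka|$. So for a bounded function $\psi$ of mean zero,
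\begin{equation}\label{eq:lip}
\bigl|\Ev[F\psi(\om_y)\,|\,\om_x,x\ne y]\bigr|\le C|\ka|\,\Ev[F\,|\,\om_x,x\ne y].
\end{equation}
Let $S$ be the average of $\psi(\om_y)$ over $R\le4M$ sites. Under the probability measure with density $F/Z$, \eqref{eq:lip} shows that $S$ is an average of bounded martingale differences plus $O(|\ka|)$. Hence
\begin{equation}\label{eq:four}
\Ev[FS^4]\le CR^{-2}Z.
\end{equation}

A {\sl fiber} at $y$ is the set of configurations obtained by varying $h_y$ with all other heights fixed. Let $D_y$ be the oscillation of $F$ on the fiber. On a fiber, $\sgn(\ka)N_s$ is nondecreasing in $h_y$, and $e^{-\ka\ell_s}$ varies by a factor $1+O(|\ka|^3)$. The variable $\om_{y+1}-\om_y$ is strictly increasing in $h_y$ and has conditional mean zero. A fiber has at most $K+1$ points, with conditional probabilities bounded below. Thus
\[
D_y\le C\sgn(\ka)\,\Ev[F(\om_{y+1}-\om_y)\,|\,\text{fiber}]+C|\ka|^3\,\Ev[F\,|\,\text{fiber}].
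\]
Let $k-j=O(M)$, and let $\xi\ge0$ not depend on $\om_j,\dots,\om_k$. Multiply by $\xi$, take expectations and sum over $y$. The first term telescopes, and \eqref{eq:lip} gives
\begin{equation}\label{eq:tele}
\sum_{y=j}^{k-1}\Ev[\xi D_y]\le C|\ka|\,\Ev[\xi F].
\end{equation}

{\sl Step 3: blocks.} Consider two subspaces of $L^2(\mu_\vr\otimes\mu_\vr)$. The first consists of the functions with zero conditional mean given $\om_0+\om_1$. The second is spanned by the products $\psi(\om_0)\psi'(\om_1)$ of two functions of mean zero. A function orthogonal to both depends only on $\om_0+\om_1$ and is a sum of two one-site functions. It is therefore affine in $\om_0+\om_1$. Since $v=f'(\vr)$, the function $w_0$ is orthogonal to these affine functions, so it lies in the sum of the two subspaces. The decomposition is bounded locally uniformly in $\vr$, because the spaces and their sum vary continuously and have constant dimensions.

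By \eqref{eq:tele} with $\xi=1$, the part from the first subspace contributes at most $C|\ka|Z$ to \eqref{eq:BG}. For a product term at the bond $(y,y+1)$ put
\[
S_R=\frac1R\sum_{y-R<x\le y}\psi(\om_x),\qquad S'_R=\frac1R\sum_{y<x\le y+R}\psi'(\om_x).
\]
The difference $S_R-S_{2R}$ is a combination, with coefficients in $[0,1]$, of the terms $\psi(\om_{x+1})-\psi(\om_x)$ with $y-2R<x<y$. Each of these has mean zero on the fibers at $x$. So for every $\ga>0$
\[
|\Ev[F(S_R-S_{2R})S'_R]|\le C\sum_{y-2R<x<y}\Ev\bigl[D_x\bigl(\ga+\ga^{-3}(S'_R)^4\bigr)\bigr].
\]
Sum over $y\in\Lambda$ and use \eqref{eq:tele} and \eqref{eq:four}. With $\ga^4=M/R^3$ the sum is at most
\[
C|\ka|\,(R\ga+MR^{-2}\ga^{-3})Z\le C(R/M)^{1/4}Z.
\]
The same bound holds for $S_{2R}(S'_R-S'_{2R})$. These bounds are summable over dyadic $R\le M$. At the last scale, $M<R\le2M$, \eqref{eq:four} gives $\sum_{y\in\Lambda}\Ev[F|S_RS'_R|]\le CZ$. This proves \eqref{eq:BG}.
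\end{proof}

Let $Y$ be stationary with slope $u\in[u_-,u_+]$, and let $\Xi(x,t)=(Y-P_u)(x-G'(u)t,\,t)$. Taking $|\ka|$ of order $(1+t)^{-1/3}$ above gives
\[
\|\Xi(x,t)-\Xi(x',t')\|_m\le C_m\bigl(1+|x-x'|^{1/2}+|t-t'|^{1/3}\bigr).
\]
The oscillation of $\Xi$ on a unit square has Poisson tails. Kolmogorov's chaining argument now gives, for $T\ge1$,
\begin{equation}\label{eq:osc}
\bigl\|\text{oscillation of $\Xi$ on }[x,x+T^{2/3}]\times[t,t+T]\bigr\|_m\le C_mT^{1/3}.
\end{equation}

\begin{lm}\label{lm:box}
Let $u\in[u_-,u_+]$, $1\le T\le r^3$, and
\[
Q=\{(x,t):t_0\le t\le t_0+2T,\ |x-x_0+G'(u)(t-t_0)|\le2r^2\}.
\]
Outside an event of probability at most $C_n(T/r^3)^n$ the following holds for every plane $P=P_u+\text{\rm const}$, every $t_1$, and every free or confined solution $H$. Suppose that $H\le P$ on the bottom of $Q$, and $H\le P+10r$ on $Q$ up to time $t_1$. In the confined case suppose also that the floor is below $P$ on $Q$ up to time $t_1$. Then $H\le P+3r$ up to time $t_1$ on the middle half of $Q$, where $2r^2$ is replaced by $r^2$.
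\end{lm}
\begin{proof}
We may assume that $r$ is large. Fix a continuous $b\ge0$ that vanishes on $[-1,1]$ and equals $10$ outside $[-3/2,3/2]$. Start a stationary solution $Y$ of slope $u$ at time $t_0$, with $|(Y-P_u)(x_0,t_0)|\le1$. Condition its initial data on the event that $Y-P_u$ is within $r/2$ of $rb((x-x_0)/r^2)$ on the bottom of $Q$. By Donsker's theorem this event has probability at least $c$.

Cover $Q$ by $Cr^2T^{-2/3}$ regions of the type in \eqref{eq:osc}. Outside an event of the stated conditional probability, $Y-P_u$ changes by at most $r/2$ along every characteristic in $Q$. An integer shift of $Y$ then lies between $P+rb$ and $P+rb+3r$, where $b$ is transported along the characteristics. The comparison principle puts $H$ below this shift. The conclusion concerns only the clocks, whose law is not affected by the conditioning.
\end{proof}

\noindent{\bf Barriers}

\hip
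Let $1\le\la\le L^{0.01}$. For $u\in[u_-,u_+]$ put
\[
z(u)=(\la+Lu^2)^{1/2},\qquad\de(u)=L^{-1.3}+\min(u-u_-,u_+-u).
\]

\begin{Def}
An $(\eta,\la)$-{\sl barrier} on the time interval $[0,S]$ is a function
\[
\Phi(x,t)=\max_{u\in U}\{ux+B(u,t)\}.
\]
Here $U\subset[u_-,u_+]$ is a closed interval, and $B$ is continuous, affine in $t$, and satisfies
\begin{itemize}
\item[\rm(B1)] $-\partial_u^2B\ge\eta L^{3/2}z(u)^{-2.92}\de(u)^{-5/2}$ as distributions,
\item[\rm(B2)] $\partial_tB-G(u)\ge\eta(\la/L+u^2)\de(u)$,
\item[\rm(B3)] $\partial_tB$ is Lipschitz in $u$ with constant $\eta^{-1}L^{-1/2}$.
\end{itemize}
\end{Def}

A barrier plus a constant is again a barrier. To arrange (B1) we use
\[
e_s(u)=\Bigl(\frac1{u_+}+\frac1{|u_-|}\Bigr)\frac s{\sL}\,(1+\sL|u|)^{-1/2}+L^{0.04}\de(u)^{-1/2},\qquad s\in[L,5L].
\]
The function $s\theta-e_s$ satisfies (B1) with some $\eta=c$. Indeed, the kinks at $u=0$ of $s\theta$ and of the first term cancel. That term contributes at least $cL^{3/2}z^{-5/2}$ to the concavity, which suffices away from $u_\pm$. The second term is convex and contributes at least $cL^{0.04}\de^{-5/2}$, which suffices away from $0$.

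\begin{pr}\label{pr:bar}
Let $\eta>0$, $W'\ge L$ and $S\ge\tau$. Outside an event of probability at most $C_{n,\eta}(W'/L)(S/\tau)\la^{-n}$ the following holds for every $(\eta,\la)$-barrier $\Phi$, every free or confined solution $H$, and all $|x_1|\le W'$, $0\le t_1\le S$.

Let $(g,\ell)=(L^{2/3},L^2)$. If $\de\ge L^{-0.6}$ on $U$, one may instead take $(g,\ell)=(\sL/4,L)$. Suppose that for $|x-x_1|\le\ell$ and $t\le t_1$ we have $H\le\Phi$ and $H(x,0)\le\Phi(x,0)-g$. In the confined case suppose also that the floor is below $\Phi-g$ there. Then $H(x_1,t_1)\le\Phi(x_1,t_1)-1$.
\end{pr}
\begin{proof}
Constants may depend on $\eta$, and we may assume that $\la$ is large. Sort the slopes $u$ into classes according to the powers of two $z,d$ with $z(u)\in[z,2z)$ and $\de(u)\in[d,2d)$. For each class set
\[
\ga=\eta z^2d/L,\qquad r=z^{0.02}\ga^{-1/2},\qquad T=10r/\ga,\qquad X=C_1r^2d^{-1/2},
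\]
with a large constant $C_1$. Then $T\ge1$ and $r^3/T=z^{0.04}/10$. In every class either $d\ge c$ or $z\ge c\sL$. Therefore
\[
r\le C(\la^{-0.49}\sL+L^{0.01}d^{-1/2}),\qquad X\le C(\la^{-0.98}L+L^{0.02}d^{-3/2}).
\]
For both choices of $(g,\ell)$ this gives $10r\le g$ and $X\le\ell$ in the classes that meet $U$.

For each class apply Lemma \ref{lm:box} to all slopes in a $1/(4r)$-net of the class, all $t_0\in T\Zb\cap[0,S]$, and all $x_0\in r^2\Zb$ with $|x_0|\le W'+X$. Since $d\ge cz^{-2.6}$, there are at most $C(W'/L)(S/\tau)z^7$ such boxes, and each $z$ belongs to $O(\log z)$ classes. Each box fails with probability at most $C_nz^{-n}$ for every $n$. Summing over dyadic $z\ge\sqrt\la/2$ gives the stated probability. Assume now that no box fails.

Let $u$ attain the maximum that defines $\Phi(x_1,t_1)$, and use the parameters of its class. Take a slope $u'$ in the net with $|u-u'|\le1/(4r)$, and a box $Q$ of slope $u'$ that has $(x_1,t_1)$ in its middle half. Choose it so that $T\le t_1-t_0\le2T$ if $t_1\ge T$, and $t_0=0$ otherwise. By \eqref{eq:G} and $Tz/\sL\le Cr^2d^{-1/2}$, a large $C_1$ ensures
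\begin{equation}\label{eq:X}
|x-x_1|+\eta^{-1}L^{-1/2}|t-t_1|\le X\quad\text{on }Q.
\end{equation}

We have $r/X\le Cdz^{0.98}/\sL$. So $z(v)$ and $\de(v)$ are comparable to $z$ and $d$ when $|v-u|\le r/X$. Also $X^2/r\le CL^{3/2}z^{-2.94}d^{-5/2}$. Thus (B1) gives $-\partial_v^2B\ge2X^2/r$ for these $v$. The concave function $v\mapsto vx_1+B(v,t_1)$ is maximal at $u$, so it is at least $X|v-u|$ below its maximum whenever $|v-u|\ge r/X$. By (B3) and \eqref{eq:X},
\[
\Phi(x,t)\le ux+B(u,t)+r\quad\text{on $Q$ up to time }t_1.
\]
Let $P=P_{u'}+\text{const}$ agree with $\Phi$ at $(x_1,t_1)$. On $Q$ it differs by at most $3r/4+CT/r^2\le r$ from the corresponding plane of slope $u$. Now (B2) yields
\[
\Phi(x,t)\le P(x,t)+2r-\ga(t_1-t)\quad\text{on $Q$ up to time }t_1.
\]
Hence $H\le P-8r$ on the bottom of $Q$. If $t_1\ge T$ this follows from $\ga T=10r$, and otherwise from $g\ge10r$. Up to time $t_1$ we also have $H\le P+2r$ on $Q$, and in the confined case the floor is below $P-8r$. Lemma \ref{lm:box} for the plane $P-8r$ gives $H(x_1,t_1)\le\Phi(x_1,t_1)-5r$.
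\end{proof}

\section{Upper bound}\label{sc:ub}

In this section and the next, $H$ is a confined solution. Fix $\ve_0\in(0,1/10]$ such that $\vp_0\le L/2$ on $[-5\ve_0L,5\ve_0L]$.

\hop
{\bf The shape of the layer}

\hip
We first show that a low stretch spreads over the whole layer in time $\tau$.

\begin{lm}\label{lm:spread}
Fix $\ve\in(0,1)$. Let $s\in[L,5L]$, $1\le\la\le L^{0.01}$ and $D=\la\sL$. Let $\mathcal I=[x_0-\ve L,x_0+\ve L]\subset[s/u_-,s/u_+]$. Outside an event of the clocks in $[0,\tau]$ of probability at most $C_{n,\ve}\la^{-n}$, every confined solution with
\[
H(\cdot,0)\le\vp_{s+D}+\sL\qquad\text{and}\qquad H(\cdot,0)\le s\ \text{ on }\mathcal I
\]
satisfies, for $0\le t\le\tau$,
\begin{gather*}
H(\cdot,\tau)\le\vp_{s+\ve D}+\sL,\qquad H(\cdot,t)\le\vp_{s+C_\ve D}+4\sL,\\
H(x_0,t)\le s+\ve D+4\sL.
\end{gather*}
\end{lm}
\begin{proof}
We may assume that $\la$ is large in terms of $\ve$. On $U=\{u:\de(u)\ge L^{-0.6}\}$ define
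\begin{align*}
B_0(u)&=\min\{s-ux_0,\ (s+C_\ve D)\theta(u)\}+4\sL,\\
B_1(u)&=(s+\ve D)\theta(u)-e_s(u)+\sL/2.
\end{align*}
Let $B=(1-\al)B_0+\al B_1$ with $\al=\al_0+(1-\al_0)t/\tau$. The constants $C_\ve\ge1$ and $\al_0\in(0,1/2]$ depend only on $\ve$ and are chosen below. The corresponding function $\Phi$ obeys the three bounds claimed for $H$. So it is enough to prove $H\le\Phi$ on $\Wc\times[0,\tau]$.

We check that $\Phi$ is an $(\eta,\la)$-barrier with $\eta$ depending only on $\ve$. Condition (B1) holds because $B_0$ is concave and $\al\ge\al_0$. Both $B_0$ and $B_1$ are $CL$-Lipschitz, which gives (B3). On $U$ we have $e_s\le C\sL$ and $0\le s-ux_0-s\theta(u)\le CL|u|$. Hence
\[
B_1-B_0\ge\ve D\theta(u)-\min(CL|u|,C_\ve D)-C\sL.
\]
For $|u|\le c\ve D/L$ this gives $\partial_tB\ge\ve\la/(4L)$. For the other $u\in U$ it gives $\partial_tB\ge-2C_\ve\la/L$, while $u^2\de(u)\ge c\min(\ve^2\la^2/L,\,L^{-0.6})$ is much larger than $C_\ve\la/L$. In both cases (B2) follows from \eqref{eq:G}.

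Next we check the gaps for $|x|\le W+L$. The endpoints of $U$ are within $L^{-0.6}$ of $u_\pm$, and $e_s\le CL^{0.34}$ there. Using these two slopes in the maximum shows that $\Phi$ exceeds the floor by at least $\sL/4$, and that $\Phi(\cdot,0)\ge\vp_0+\frac32\sL$. The slope $u=0$ gives $\Phi(\cdot,0)\ge s+\sL$. Finally use $u=\pm\nu$, where $\nu=6D/(\ve L)$. If $C_\ve$ is large, then $B_0(u)=s-ux_0+4\sL$ at these slopes. So
\[
\Phi(x,0)\ge s+\nu|x-x_0|-\al_0CL\nu-C\sL.
\]
Choose $\al_0$ with $\al_0C\le\ve/2$. Then $\Phi(x,0)\ge s+3D-C\sL\ge s+D+2\sL$ for $x\notin\mathcal I$. Together these bounds give $H(\cdot,0)\le\Phi(\cdot,0)-\sL/4$.

Let $E$ be the supremum of $H-\Phi$ over $|x|\le W+L$, $t\le\tau$, and suppose $E\ge0$. Proposition \ref{pr:bar} applied to $\Phi+E$ gives $H-\Phi\le E-1$ on $\Wc$. Outside $\Wc$ the solution equals the floor, so the same bound holds there. This contradicts the definition of $E$.
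\end{proof}

Define the lower and upper levels
\[
a(t)=\min_xH(x,t),\qquad a_k=a(k\tau),\qquad b_k=\inf\{s\ge0:H(\cdot,k\tau)\le\vp_s+\sL\}.
\]
Then $\vp_{a_k}\le H(\cdot,k\tau)\le\vp_{b_k}+\sL$. Let $\Fc_k$ be generated by the clocks up to time $k\tau$, and let $n_0=\lfloor c_0\sL\rfloor$ with a small constant $c_0$.

\begin{lm}\label{lm:range}
For every initial configuration and every $t\ge\tau$,
\begin{equation}\label{eq:drop}
\Bigl\|a(0)-\inf_{t'\le t}a(t')\Bigr\|_m\le C_mt^{1/3}.
\end{equation}
If $H$ starts from $\vp_s$ with $s\in[2L,4L]$ and $c_0$ is small enough, then w.o.p.
\begin{equation}\label{eq:range}
\vp_{s-L/5}\le H(\cdot,t)\le\vp_{s+L/5}+4\sL\qquad\text{for all }t\le(n_0+1)\tau.
\end{equation}
\end{lm}
\begin{proof}
Let $Y$ be stationary with slope $0$. By \eqref{eq:osc}, its oscillation on $\Wc\times[0,t]$ has $L^m$ norm at most $C_mt^{1/3}$. Shift $Y$ by an integer so that its supremum there is just below $\min(a(0),6L)=a(0)+O(1)$. The comparison principle gives $Y\le H$ on this rectangle, and \eqref{eq:drop} follows. It implies the lower bound in \eqref{eq:range}, and hence also $b_k\ge L$.

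On the event $b_k\in[L,4.5L]$, apply Lemma \ref{lm:spread} at time $k\tau$, with level $b_k+\sL$, $x_0=0$ and $\ve=\ve_0$. With conditional probability at least $1-C_n\la^{-n}$ given $\Fc_k$,
\begin{equation}\label{eq:up}
b_{k+1}\le b_k+2D,\qquad H(\cdot,t)\le\vp_{b_k+CD}+4\sL\quad\text{for }k\tau\le t\le(k+1)\tau.
\end{equation}
So the variables $\min\{(b_{k+1}-b_k)^+,2L^{0.51}\}\,{\bf1}\{L\le b_k\le4.5L\}$ have conditional means at most $C\sL$, and w.o.p.\ the truncation is never active. By Azuma's inequality their sum over $k\le n_0$ is w.o.p.\ at most $Cc_0L+L^{0.8}\le L/10$. Since $b_0\le s$, we get $b_k\le s+L/10$ for all $k\le n_0$. Now use \eqref{eq:up} with $\la=L^{0.01}$.
\end{proof}

From now on $H$ starts from $\vp_s$ with $s\in[2L,4L]$. To bring $b_k$ close to $a_k$ with Lemma \ref{lm:spread}, we must exclude narrow holes. The next lemma gives the approximate convexity needed for this.

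\begin{lm}\label{lm:sturm}
Let $Y$ be stationary with slope $u$, where $|u|\le L^{-1/4}$, and let $Z=H-Y$. Let $O_k$ be the oscillation of $Y(x,k\tau)-ux$ over $x\in\Wc$. Then w.o.p., at all times up to $n_0\tau$ and for all sites $x<y<z$ in $\Wc$,
\begin{equation}\label{eq:sturm}
Z(y)\le\max\{Z(x),Z(z)\}+O_0+5\sL.
\end{equation}
\end{lm}
\begin{proof}
W.o.p.\ \eqref{eq:range} holds, and $|Y(x,t)-Y(y,t)|\le L^{-1/8}|x-y|+L^{1/4}$ for all $x,y\in\Wc$ and $t\le n_0\tau$. Work on this event. Call a triple that violates \eqref{eq:sturm} a {\sl bump}. There is no bump at time $0$, because $\vp_s$ is convex.

In any bump, $H(y)>\vp_0(y)+4\sL$. Otherwise, if $y\ge0$, we would have
\[
Z(z)\ge\vp_0(z)-Y(z)\ge\vp_0(y)-Y(y)-L^{1/4}\ge Z(y)-5\sL,
\]
and if $y<0$ the same with $x$ in place of $z$. By \eqref{eq:range} it follows that $H(y)\le4.2L+4\sL$, and then $H(x),H(z)\le5L$. So $H$ is above the floor at $y$ and below the ceiling at $x$ and $z$, and all three sites are far from the ends of $\Wc$.

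Consequently the first bump cannot be created by a wall, or by a site entering $\Wc$. It must be created by the free update of $H$ and $Y$ at one of the three sites, say $i$. This update is monotone, uses only nearest neighbors, and commutes with constants. So the new $Z(i)$ lies between the minimum and the maximum of the old values $Z(i-1),Z(i),Z(i+1)$. Replace $i$ by the site of this maximum if $i=y$, and by the site of this minimum otherwise. The middle site of the resulting triple differs from the outer ones, since its value is larger. This triple was a bump before the update, a contradiction.
\end{proof}

\begin{pr}\label{pr:shape}
For $k\le n_0$ let
\[
R_k=\sup\{|H(x,t)-\vp_{a_k}(x)|:x\in\mathbb R,\ k\tau\le t\le(k+1)\tau\}.
\]
Then $\|R_k\|_m\le C_m\sL$.
\end{pr}
\begin{proof}
Put $\Delta_k=b_k-a_k$. We claim that for $k<n_0$, $1\le\la\le L^{0.01}$ and $D=\la\sL$,
\begin{equation}\label{eq:half}
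\Pv\{\Delta_k\le D,\ \Delta_{k+1}>D/2\}\le C_n\la^{-n}.
\end{equation}
We may assume \eqref{eq:range} and that $\la$ is large. Let $x_*\in[a_k/u_-,a_k/u_+]$ be the leftmost site at which $H(\cdot,k\tau)$ is minimal. Suppose $x_*\le0$. The other case is symmetric, with slope $-u$ below.

Let $z$ be the last site to the left of $a_k/u_+$. If $\Delta_k\le D$, then $H(z,k\tau)\le a_k+2D$. Take $u=C_2D/L$, with $C_2$ such that $u(z-x_*)\ge2D$. Lemma \ref{lm:sturm} gives
\[
H(y,k\tau)\le a_k+u(y-x_*)+O_0+O_k+5\sL\qquad\text{for }x_*\le y\le z.
\]
Outside an event of probability $C_n\la^{-n}$, the last three terms add up to at most $D/16$. With $\ve=\min\{\ve_0,1/(32C_2)\}$ we then have $H(\cdot,k\tau)\le a_k+D/8$ on $[x_*,x_*+2\ve L]$. This property is $\Fc_k$-measurable. Lemma \ref{lm:spread} with level $a_k+D/8$ gives $b_{k+1}\le a_k+D/4$, and \eqref{eq:drop} gives $a_{k+1}\ge a_k-D/4$. Both hold outside conditional probability $C_n\la^{-n}$. This proves \eqref{eq:half}.

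We have $\Delta_0\le0$. For $\la\in[L^{0.01}/2,L^{0.01}]$, summing \eqref{eq:half} over $k$ shows that w.o.p.\ all $\Delta_k\le D/2$. For smaller $\la$ use
\[
\Pv\{\Delta_{k+1}>D/2\}\le\Pv\{\Delta_k>D\}+C_n\la^{-n}
\]
repeatedly, doubling $\la$ each time, until time $0$ or this range of $\la$ is reached. We get $\Pv\{\Delta_k>D\}\le C_n\la^{-n}$. With \eqref{eq:drop} and \eqref{eq:up} this gives $\Pv\{R_k>CD\}\le C_n\la^{-n}$ for $\la\le L^{0.01}$. Since always $R_k\le7L$, the moment bound follows.
\end{proof}

\noindent{\bf Proof of the upper bound}

\hip
Let $F_n(s)$ be the mean of $a_n$ for the confined solution started from $\vp_{\min(s,6L)}$. By \eqref{eq:mono}, for $\Fc_k$-measurable $s,R\ge0$,
\begin{equation}\label{eq:F}
\begin{aligned}
H(\cdot,k\tau)\le\vp_s+R&\quad\Longrightarrow\quad\Ev[a_{k+n}|\Fc_k]\le F_n(s)+R+C,\\
H(\cdot,k\tau)\ge\vp_s-R&\quad\Longrightarrow\quad\Ev[a_{k+n}|\Fc_k]\ge F_n(s)-R-C.
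\end{aligned}
\end{equation}
Since $\vp_{s'}\le\vp_s+s'-s$ for $s\le s'$, we also have
\begin{equation}\label{eq:narrow}
F_n(s')-s'\le F_n(s)-s+C\qquad(s\le s').
\end{equation}
In words, a narrower layer rises at least as fast.

\begin{pr}\label{pr:ub}
For $s\in[2L,4L]$ and $1\le n\le n_0$,
\[
\|a_n-s\|_m\le C_mn\sL,\qquad\|a_n-\Ev a_n\|_m\le C_m\sqrt{nL}.
\]
\end{pr}
\begin{proof}
The first bound follows from $|a_{k+1}-a_k|\le R_k$. For the second let $M_k=\Ev[a_n|\Fc_k]$. By \eqref{eq:F}, $M_{k+1}$ is within $R_k+C$ of the $\Fc_k$-measurable variable $F_{n-k-1}(a_k)$. Hence $\|M_{k+1}-M_k\|_m\le C_m\sL$. Burkholder's inequality completes the proof.
\end{proof}

\section{Lower bound}\label{sc:lb}

\noindent{\bf Lowering the whole layer}

\hip
The level is defined only up to the roughness of the layer, which has order $\sL$. We need a fluctuation that is larger than this by any given factor and still has probability bounded below in $L$. We obtain it by reversing in time the erosion of a hill.

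\begin{lm}\label{lm:low}
For every $N\ge1$ there is a $\pi(N)>0$ such that, for large $L$ and $s\in[2L,4L]$, the solution started from $\vp_s$ satisfies
\[
\Pv\bigl\{H(\cdot,2\tau)\le\vp_{s-N\sL}+\sL\bigr\}\ge\pi(N).
\]
\end{lm}
\begin{proof}
Let $\la\ge10N$ be a large constant and $D=\la\sL$. Put $\mathcal I_0=[-\ve_0L,\ve_0L]$, $\mathcal I_\pm=\pm[3\ve_0L,5\ve_0L]$ and $Q=[-4\ve_0L,4\ve_0L]\times[0,\tau]$.

{\sl Step 1.} Let $Y$ be stationary with slope $0$ and $|Y(0,0)-2L-3D/4|\le1$. By Donsker's theorem, with probability at least $c(\la)$ its initial data satisfy
\[
Y\le2L+D\text{ on }\Wc,\qquad Y\le2L-D\text{ on }\mathcal I_\pm,\qquad Y\ge2L+D/2\text{ on }\mathcal I_0.
\]
Start a confined solution $H'$ from $Y(\cdot,0)$, truncated at the floor and the ceiling. W.o.p.\ $Y\le5L$ on $\Wc\times[0,\tau]$, and then $Y\le H'$ there. Apply Lemma \ref{lm:spread} to $H'$ at level $2L$, once with $\mathcal I_+$ and once with $\mathcal I_-$. With conditional probability at least $1/2$ we get $Y\le2L+D/5$ on the top and on the two lateral sides of $Q$. The initial values on $\mathcal I_0$ are higher than this by at least $3D/10$.

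By \eqref{eq:rev}, the field $-Y(-x,\tau-t)$ has the same law of increments as $Y$, up to a bounded shift in $x$. Since $Y$ is Lipschitz in $x$, we conclude that
\begin{equation}\label{eq:dip}
\Pv\Bigl\{\max_{\mathcal I_0}Y(\cdot,\tau)\le\inf_{\partial Q}Y-D/4\Bigr\}\ge c(\la).
\end{equation}

{\sl Step 2.} By Lemma \ref{lm:spread} there is a constant $C_3$, independent of $\la$, such that with $s_1=s+C_3\sL$ the event
\[
\mathcal A=\bigl\{H(\cdot,t)\le\vp_{s_1}+4\sL\text{ for }t\le\tau,\quad H(\cdot,\tau)\le\vp_{s_1}+\sL\bigr\}
\]
has probability at least $1/2$. Let $H''$ evolve like $H$, but with the additional ceiling $\lceil\vp_{s_1}+4\sL\rceil$. On $\mathcal A$ it equals $H$ up to time $\tau$.

Shift $Y$ by an integer so that its infimum on $\partial Q$ is just above $s_1+5\sL$. W.o.p.\ it is then above the floor in $Q$, and hence above $H''$ in $Q$. If $\la$ is large, \eqref{eq:dip} shows that
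\[
\mathcal B=\{H''(\cdot,\tau)\le s-D/5\text{ on }\mathcal I_0\}
\]
has probability at least $c(\la)/2$.

Both $\mathcal A$ and $\mathcal B$ are preserved when a deposition ring is deleted or a removal ring is added. Events of a Poisson process that are both increasing on one part of the space and decreasing on its complement are positively correlated (the Harris--FKG inequality, \cite[Theorem 20.4]{lp}). Hence $\Pv(\mathcal A\cap\mathcal B)\ge c(\la)/4$.

{\sl Step 3.} On $\mathcal A\cap\mathcal B$, apply Lemma \ref{lm:spread} at time $\tau$, with level $s-D/5$ and interval $\mathcal I_0$. With conditional probability at least $1/2$ it gives $H(\cdot,2\tau)\le\vp_{s-D/10}+\sL$.
\end{proof}

By Proposition \ref{pr:shape} and \eqref{eq:drop}, we can fix $C_*$ such that for all starting levels in $[2L,4L]$ and all $k\le n_0$,
\[
\Pv\{R_k\le C_*\sL\}\ge\tfrac34,\qquad\Pv\{a_{k+2}\ge a_k-C_*\sL\,|\,\Fc_k\}\ge\tfrac12.
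\]
The next lemma says that the variance grows linearly as long as a change of level is remembered.

\begin{lm}\label{lm:crit}
Fix $N\ge1$ and let $L$ be large. Let $s\in[2L,4L]$, $2\le n\le n_0$ and $\mathcal J\subset[2L,4L]$. Suppose that $\Pv\{a_k\in\mathcal J\}\ge3/4$ for all $k\le n$, and
\begin{equation}\label{eq:sens}
F_j(a)-F_j(a-N\sL)\ge(2C_*+3)\sL\qquad\text{for all }a\in\mathcal J,\ j\le n.
\end{equation}
Then $\Vv\,a_n\ge c\,\pi(N)\,nL$, with an absolute constant $c$.
\end{lm}
\begin{proof}
Let $M_k=\Ev[a_n|\Fc_k]$, $k\le n-2$ and $j=n-k-2$. Consider the $\Fc_k$-measurable event that $a_k\in\mathcal J$ and $H(\cdot,k\tau)\le\vp_{a_k}+C_*\sL$. It has probability at least $1/2$. On this event, Lemma \ref{lm:low}, \eqref{eq:mono} and \eqref{eq:F} show that
\[
M_{k+2}\le F_j(a_k-N\sL)+(C_*+1)\sL+C
\]
with conditional probability at least $\pi(N)$. Also
\[
M_{k+2}\ge F_j(a_k)-C_*\sL-C
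\]
with conditional probability at least $1/2$. By \eqref{eq:sens} the second bound exceeds the first by at least $\sL$. So $\Ev(M_{k+2}-M_k)^2\ge\pi(N)L/4$. Sum over even $k$.
\end{proof}

\noindent{\bf Proof of the lower bound}

\hip
We use Lemma \ref{lm:crit} twice. The first use, over a bounded number of time steps, produces an upward drift. The drift then gives \eqref{eq:sens} for long times.

\begin{lm}\label{lm:drift}
There is an integer $A$ such that, for large $L$, $s\in[2L,3.25L]$ and $0\le n\le n_0-A$,
\[
F_{n+A}(s)\ge F_n(s)+\sL.
\]
\end{lm}
\begin{proof}
Fix $A\ge2$ and take $L$ large in terms of $A$. The constants $c,C$ in this proof do not depend on $A$. Put $d_j(s)=F_j(s)-s$ for $0\le j\le A$. By Proposition \ref{pr:ub}, $|d_j|\le CA\sL$ on $[3.5L,4L]$. Divide this range into $\lfloor L^{1/4}\rfloor$ equal intervals. By telescoping, one of them, say $[s',s'']$, satisfies
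\[
\sum_{j\le A}\bigl(d_j(s')-d_j(s'')\bigr)\le CA^2L^{1/4}.
\]
By \eqref{eq:narrow} each $d_j$ is nonincreasing up to a bounded error. So each $d_j$ has oscillation at most $\sL$ on $[s',s'']$.

Let $\mathcal J$ be the middle half of this interval. Then \eqref{eq:sens} holds with $n=A$ and $N=2C_*+4$. Start the solution from $\vp_{s_*}$, where $s_*$ is the midpoint. Since $\mathcal J$ has length of order $L^{3/4}$, Proposition \ref{pr:ub} gives $\Pv\{a_k\in\mathcal J\}\ge3/4$ for $k\le A$. Lemma \ref{lm:crit} now gives $\Vv\,a_A\ge cAL$. H\"older's inequality and the fourth moment bound of Proposition \ref{pr:ub} turn this into $\Ev|a_A-\Ev a_A|\ge c\sqrt{AL}$. On the other hand, \eqref{eq:drop} gives
\[
\Ev|a_A-\Ev a_A|\le2\Ev|a_A-s_*|=2d_A(s_*)+4\Ev(s_*-a_A)^+\le2d_A(s_*)+CA^{1/3}\sL.
\]
We can therefore fix $A$ so large that $d_A(s_*)\ge3\sL$.

By \eqref{eq:narrow}, $F_A(a)\ge a+3\sL-C$ for all $a\le3.5L$. So by \eqref{eq:F}, $\Ev[a_{n+A}|\Fc_n]\ge a_n+2\sL$ on the event $a_n\le3.5L$. For starting levels $s\in[2L,3.25L]$ this event holds w.o.p.\ by \eqref{eq:range}. Take expectations.
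\end{proof}

\begin{pr}\label{pr:lb}
For the solution started from $\vp_{3L}$ and for $C\le n\le n_0/2$,
\[
\Ev a_n-3L\ge cn\sL,\qquad\Vv\,a_n\ge cnL.
\]
\end{pr}
\begin{proof}
The first bound follows by iterating Lemma \ref{lm:drift}, with \eqref{eq:drop} for the fewer than $A$ remaining steps.

For the second bound we compare raising the initial level with running the process longer. Let $s\in[2L,3.25L]$ and $j\le n_0/2$, and let $k$ and $N$ be constants. We have
\[
H(\cdot,kA\tau)\le\vp_{s+N\sL}+(a_{kA}-s-N\sL)^++R_{kA}.
\]
Hence Lemma \ref{lm:drift}, \eqref{eq:F} and Proposition \ref{pr:shape} give
\[
F_j(s)+k\sL\le F_{j+kA}(s)\le F_j(s+N\sL)+\Ev(a_{kA}-s-N\sL)^++C_4\sL,
\]
where $C_4$ does not depend on $k$ or $N$. First fix an integer $k\ge C_4+2C_*+4$. Then use Proposition \ref{pr:ub} to fix $N$ so that the expectation on the right is at most $\sL$. This proves \eqref{eq:sens} for $\mathcal J=[2.75L,3.25L]$. By \eqref{eq:range}, the levels of the solution started from $\vp_{3L}$ stay in $\mathcal J$ w.o.p. Lemma \ref{lm:crit} completes the proof.
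\end{proof}

\section{Removing the walls}\label{sc:end}

\noindent{\bf The free process on one scale}

\begin{lm}\label{lm:free}
Let $H$ be the free solution and $\bar H$ the confined solution started from $\vp_{3L}$. Then w.o.p.\ $|H-\bar H|\le CL^{0.72}$ for $|x|\le L^{10}$ and $t\le n_0\tau$.
\end{lm}
\begin{proof}
We first show that a free solution $H'$ with deterministic initial data between $\vp_0$ and $\vp_{5L}+4\sL$ satisfies w.o.p.
\begin{equation}\label{eq:free}
\vp_0-L^{0.7}\le H'\le\vp_{6L}+L^{0.7}\qquad\text{for }|x|\le2L^{10},\ t\le L^{1.98}.
\end{equation}

For the upper bound take $\la=L^{0.01}$, $U=[u_-,u_+]$ and
\[
B(u,t)=5L\theta(u)-e_{5L}(u)+\tfrac12L^{0.7}+t\bigl(\la\theta(u)/L+L^{-1.3}\bigr).
\]
By \eqref{eq:G} this defines a $(c,\la)$-barrier $\Phi$. Since $0\le e_{5L}\le2L^{0.69}$, we have $H'(\cdot,0)\le\Phi(\cdot,0)-L^{2/3}$, and $\Phi\le\vp_{6L}+L^{0.7}$ up to time $L^{1.98}$. Counting clock rings shows that w.o.p.\ $H'\le\Phi+\lceil L^3\rceil$ for $|x|\le3L^{10}$ during this time. Apply Proposition \ref{pr:bar} to $\Phi+k$ for $k=\lceil L^3\rceil,\dots,1$. Each application lowers the bound by one and shortens the spatial interval by $L^2$ at both ends. We arrive at $H'\le\Phi$ for $|x|\le2L^{10}$.

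For the lower bound fix $(x,t)$ and $u\in\{u_-,u_+\}$, and put $x'=x+G'(u)t$. Let $Y$ be stationary with slope $u$ and $|Y(x',0)-ux'|\le1$. A centered random walk with bounded steps stays nonpositive for $n$ steps with probability at least $cn^{-1/2}$. So with probability at least $cL^{-3}$ we have $Y(y,0)\le uy+C$ for all $|y-x'|\le L^3$. Condition on this event, which is independent of the clocks. Events of overwhelming probability remain so. Finite speed of propagation and \eqref{eq:osc} then give w.o.p.
\[
H'(x,t)\ge Y(x,t)-C\ge ux-L^{0.69}.
\]
A union bound over a unit grid, with Poisson bounds inside its cells, proves \eqref{eq:free}.

Now divide $[0,n_0\tau]$ into at most $L^{0.02}$ intervals of length at most $L^{1.98}$. At the beginning of each interval start a free solution $H'$ from the current state of $\bar H$. By \eqref{eq:range} and the Markov property, \eqref{eq:free} applies. With $n=\lceil2L^{0.7}\rceil$, the solution $H'+n$ stays above the floor and $H'-n$ stays below the ceiling for $|x|\le2L^{10}$. The comparison principle gives $|H'-\bar H|\le n$ there during the interval. By finite speed of propagation the errors of successive intervals add up, on a spatial interval that shrinks by $O(L^2)$ in total.
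\end{proof}

\begin{pr}\label{pr:scale}
There is a $c_1>0$ with the following property. Let $s$ be large and $s^{7/4}\le T\le c_1s^2$. Start a free solution $H$ from $\vp_s$ at any time $t'$. There is a random variable $a\in[0,3s]$, determined by the clocks in $[t',t'+T]$, such that
\[
cT/s\le\Ev a-s\le CT/s,\qquad\|a-\Ev a\|_m\le C_mT^{1/2}s^{-1/4},\qquad\Vv\,a\ge cTs^{-1/2},
\]
and with probability at least $1-C_ns^{-n}$
\[
|H(x,t'+T)-\vp_a(x)|\le s^{0.73}\qquad\text{for all }|x|\le s^9.
\]
\end{pr}
\begin{proof}
Take $L=s/3$, and let $a$ be the level $a_n$ of the confined solution, with $n=\lfloor T/\tau\rfloor$. Combine Propositions \ref{pr:shape}, \ref{pr:ub} and \ref{pr:lb} with Lemma \ref{lm:free}.
\end{proof}

\noindent{\bf Proof of Theorems \ref{tm:main} and \ref{tm:shape}}

\hip
Let $t$ be large. From here on, overwhelming probability refers to powers of $t$. The current is bounded by $Ct$ plus a Poisson variable of mean $Ct$, so exceptional events do not affect the moment bounds.

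Let $H$ be the free solution started from $\vp_{s_0}$, where $s_0=t^{1/4}$. By \eqref{eq:init} and finite speed of propagation, at time $t$ it is w.o.p.\ within $Ct^{1/3}$ of the solution in the theorems for all $|x|\le t$. It therefore suffices to study $H$.

For a small $\ga>0$ put
\[
t_j=\bigl((1+\ga)^j-1\bigr)\sqrt t,\qquad T_j=t_{j+1}-t_j=\ga(\sqrt t+t_j).
\]
We choose $\ga\in[\ga_1/2,\ga_1]$ such that $t_k=t$ for an integer $k$, where $\ga_1$ is a small constant. Write $a^{(j)}(s)$ for the variable of Proposition \ref{pr:scale} with starting level $s$ and time interval $[t_j,t_{j+1}]$. Define deterministic levels by $s_{j+1}=\Ev a^{(j)}(s_j)$.

As long as the proposition applies, $cT_j\le s_{j+1}^2-s_j^2\le CT_j$. Hence
\begin{equation}\label{eq:sj}
c(\sqrt t+t_j)\le s_j^2\le C(\sqrt t+t_j),
\end{equation}
with constants that do not depend on $\ga$. If $\ga_1$ is small and $t$ is large, \eqref{eq:sj} implies $s^{7/4}\le T_j\le c_1s^2$ for all $s\in[s_j/2,2s_j]$. By induction the proposition applies at every step, and \eqref{eq:sj} holds for all $j\le k$. In particular, the $s_j$ grow geometrically up to constant factors.

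Put $\xi_j=|a^{(j)}(s_j)-s_{j+1}|+2s_j^{0.73}$, so that $\|\xi_j\|_m\le C_ms_j^{3/4}$. On each interval $[t_j,t_{j+1}]$ compare $H$ with the free solution started from $\vp_{s_j}$ at time $t_j$. Since $s_j^9\ge t^2$, finite speed of propagation gives w.o.p.
\[
\sup_{|x|\le t^2/2}|H(x,t_j)-\vp_{s_j}(x)|\le C+\sum_{i<j}\xi_i\qquad(j\le k).
\]
It follows that
\begin{equation}\label{eq:conc}
\|H(0,t_j)-s_j\|_m\le C_ms_j^{3/4}.
\end{equation}
For $j=k$, \eqref{eq:sj} and \eqref{eq:conc} prove \eqref{eq:mean} and the upper bound in \eqref{eq:mom}.

Next define random levels by $\sigma_0=s_0$ and $\sigma_{j+1}=a^{(j)}(\sigma_j)$ if $\sigma_j\in[s_j/2,2s_j]$. Otherwise set $\sigma_{j+1}=s_{j+1}$. We claim that w.o.p., for all $j\le k$,
\begin{equation}\label{eq:sigma}
\sigma_j\in[s_j/2,2s_j],\qquad\sup_{|x|\le t^2-Ct_j}|H(x,t_j)-\vp_{\sigma_j}(x)|\le C+3\sum_{i<j}s_i^{0.73}.
\end{equation}
Both statements hold for $j=0$. Given both for $j$, the second one for $j+1$ follows from Proposition \ref{pr:scale}, applied conditionally at time $t_j$, and finite speed of propagation. The first one for $j+1$ then follows from the second at $x=0$ and \eqref{eq:conc}.

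For $j=k$ the error in \eqref{eq:sigma} is at most $Ct^{0.365}$. In particular $|H(0,t)-\sigma_k|\le Ct^{0.365}$ w.o.p. Written in the original coordinates, \eqref{eq:sigma} gives Theorem \ref{tm:shape}.

Finally, condition on the clocks up to time $t_{k-1}$. On the event $\sigma_{k-1}\in[s_{k-1}/2,2s_{k-1}]$, the conditional variance of $\sigma_k$ is at least $cT_{k-1}s_{k-1}^{-1/2}\ge ct^{3/4}$. Hence $\Vv\,\sigma_k\ge ct^{3/4}$. Since $0.365<3/8$, also $\Vv\,J(t)\ge ct^{3/4}$. H\"older's inequality and the upper bound for $m=4$ give $\Ev|J(t)-\Ev J(t)|\ge ct^{3/8}$. This proves the lower bound in \eqref{eq:mom} for every $m\ge1$.\qed

\begin{thebibliography}{99}
\small
\bibitem{ach} A.~Aggarwal, I.~Corwin and M.~Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.
\bibitem{bgrs} C.~Bahadoran, H.~Guiol, K.~Ravishankar and E.~Saada. Euler hydrodynamics of one-dimensional attractive particle systems. {\em Ann. Probab.} 34 (2006), 1339--1369.
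\bibitem{bk} M.~Bal\'azs and J.~Komj\'athy. Order of current variance and diffusivity in the rate one totally asymmetric zero range process. {\em J. Stat. Phys.} 133 (2008), 59--78.
\bibitem{bks} M.~Bal\'azs, J.~Komj\'athy and T.~Sepp\"al\"ainen. Microscopic concavity and fluctuation bounds in a class of deposition processes. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012), 151--187.
\bibitem{bntt} M.~Bal\'azs, A.~L.~Nagy, B.~T\'oth and I.~T\'oth. Coexistence of shocks and rarefaction fans: complex phase diagram of a simple hyperbolic particle system. {\em J. Stat. Phys.} 165 (2016), 115--125.
\bibitem{exact} M.~Bal\'azs and T.~Sepp\"al\"ainen. Exact connections between current fluctuations and the second class particle in a class of deposition models. {\em J. Stat. Phys.} 127 (2007), 431--455.
\bibitem{bs} M.~Bal\'azs and T.~Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. {\em Ann. of Math.} 171 (2010), 1237--1265.
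\bibitem{baso} G.~Barles and P.~E.~Souganidis. Convergence of approximation schemes for fully nonlinear second order equations. {\em Asymptotic Anal.} 4 (1991), 271--283.
\bibitem{coco} C.~Cocozza-Thivent. Processus des misanthropes. {\em Z. Wahrsch. Verw. Gebiete} 70 (1985), 509--523.
\bibitem{cdz} A.~A.~Contreras Hip, S.~Das and A.~Zitridis. Fluctuation exponents of the open KPZ equation in the maximal current phase. arXiv:2508.11094.
\bibitem{dema} B.~Derrida, M.~R.~Evans and K.~Mallick. Exact diffusion constant of a one-dimensional asymmetric exclusion model with open boundaries. {\em J. Stat. Phys.} 79 (1995), 833--874.
\bibitem{demu} B.~Derrida, M.~R.~Evans and D.~Mukamel. Exact diffusion constant for one-dimensional asymmetric exclusion models. {\em J. Phys. A} 26 (1993), 4911--4918.
\bibitem{dgk} A.~Dunlap, Y.~Gu and T.~Komorowski. Fluctuation exponents of the KPZ equation on a large torus. arXiv:2111.03650.
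\bibitem{fn} P.~L.~Ferrari and P.~Nejjar. Anomalous shock fluctuations in TASEP and last passage percolation models. {\em Probab. Theory Related Fields} 161 (2015), 61--109.
\bibitem{gj} P.~Gon\c calves and M.~Jara. Nonlinear fluctuations of weakly asymmetric interacting particle systems. {\em Arch. Ration. Mech. Anal.} 212 (2014), 597--644.
\bibitem{joh} K.~Johansson. Shape fluctuations and random matrices. {\em Comm. Math. Phys.} 209 (2000), 437--476.
\bibitem{gen} {\em KPZ and Edwards--Wilkinson scale fluctuation bounds for a generalized class of lattice growth models.} Preprint, arXiv:2612.24334.
\bibitem{km} J.~Krug and P.~Meakin. Universal finite-size effects in the rate of growth processes. {\em J. Phys. A} 23 (1990), L987--L994.
\bibitem{lns} B.~Landon, C.~Noack and P.~Sosoe. KPZ-type fluctuation exponents for interacting diffusions in equilibrium. arXiv:2011.12812.
\bibitem{lp} G.~Last and M.~Penrose. {\em Lectures on the Poisson Process.} Cambridge University Press, 2018.
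\bibitem{lig} T.~M.~Liggett. Coupling the simple exclusion process. {\em Ann. Probab.} 4 (1976), 339--356.
\bibitem{mqr} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. {\em Acta Math.} 227 (2021), 115--203.
\bibitem{ps} V.~Popkov and G.~M.~Sch\"utz. Steady-state selection in driven diffusive systems with open boundaries. {\em Europhys. Lett.} 48 (1999), 257--263.
\bibitem{rez} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Zb^d$. {\em Comm. Math. Phys.} 140 (1991), 417--448.
\bibitem{sep} T.~Sepp\"al\"ainen. Second-order fluctuations and current across characteristic for a one-dimensional growth model of independent random walks. {\em Ann. Probab.} 33 (2005), 759--797.
\end{thebibliography}

\end{document}
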